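\documentclass[a4paper,11pt,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb B}
\newcommand{\m}{\mathfrak m}
\newcommand{\dist}{\mathsf d}
\newcommand{\di}{\mathop{}\!\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\bD}{\boldsymbol\Delta}
\newcommand{\bR}{\mathbf R}
\newcommand{\bN}{\mathbf N}
\newcommand{\st}{\mathsf t}
\newcommand{\se}{\mathsf s}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\Hess}{Hess}
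\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Sharp convergence rates for the heat kernel embedding\\ of noncollapsed $\RCD(K,N)$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how fast the rescaled pull-back metrics of the heat kernel embedding of a compact noncollapsed $\RCD(K,N)$ space converge to the Riemannian metric. For every $1\le p<\infty$ the error in $L^p$ is at most $Ct^{1/(2p)}$, and at most $Ct^{1/p}$ if the space has no boundary. Both exponents are optimal, and $C$ depends only on $K$, $N$ and bounds on volume and diameter. The main step is an estimate of order $r^2$ for the integrated volume deficit of balls of radius $r$. On smooth manifolds it gives the $L^1$ bound on Ricci curvature conjectured by Naber.
\end{abstract}

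\tableofcontents

\section{Introduction}

At small times the heat kernel embeds a closed Riemannian manifold almost isometrically into a Hilbert space. The construction needs no smoothness, and it is natural to ask how accurate it is when only a lower Ricci bound, the dimension, the volume and the diameter are known. In this paper we find the exact order of the error.

\subsection*{The embedding into $L^2$}

Let $p_t(x,y)$ be the heat kernel of an $N$-dimensional space with measure $\m$. The map $\Phi_t(x)=p_t(x,\cdot)\in L^2(\m)$ induces the metric $g_t=\int \di_xp_t\otimes\di_xp_t\di\m(y)$. Put
\[
\bar g_t:=4(8\pi)^{N/2}\,t^{(N+2)/2}g_t .
\]
On a closed manifold, B\'erard, Besson and Gallot \cite{BBG} proved
\begin{equation}\label{bbg}
\bar g_t=g-\tfrac{2t}3\bigl(\Ric-\tfrac12\Scal\,g\bigr)+O(t^2),
\end{equation}
with a remainder that depends on higher order information about $g$.

\subsection*{Noncollapsed spaces and our convergence results}

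Ambrosio, Honda, Portegies and Tewodrose \cite{AHPT} proved that suitable rescalings of $g_t$ converge to $g$ in $L^p$, $p<\infty$, on every compact $\RCD^*(K,N)$ space; see \cite{BGHZ} for noncompact spaces. They also showed that the convergence is uniform among noncollapsed spaces, meaning $\m=\cH^N$, with volume at least $v$ and diameter at most $D$ \cite[Th.~6.8, 6.9]{AHPT}. Their proof is by contradiction and gives no rate, and we know of no later work that provides one. Uniformity fails under collapse, and convergence fails for $p=\infty$ \cite[Ex.~6.1, Rem.~5.11]{AHPT}.

We prove in Theorem~\ref{main} that, under the same assumptions, for all $1\le p<\infty$ and $0<t\le1$,
\begin{equation}\label{intro}
\|\bar g_t-g\|_{L^p}\le C(K,N,v,D)\begin{cases}t^{1/(2p)}&\text{in general,}\\ t^{1/p}&\text{if }\partial X=\emptyset .\end{cases}
\end{equation}
Both exponents are optimal for every $p$ and every $N\ge2$. The same bounds hold if only about $(t^{-1}\log t^{-1})^{N/2}$ eigenfunctions are used.

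\subsection*{Volumes of balls and the integral of curvature}

By \eqref{bbg}, the case $p=1$ of \eqref{intro} contains an $L^1$ bound on curvature. We deduce \eqref{intro} from the local estimate of Theorem~\ref{volume}: on an $\RCD(-1,N)$ space without boundary and with $\cH^N(B_1(o))\ge v$,
\begin{equation}\label{introvol}
\int_{B_1(o)}\Bigl|1-\frac{\cH^N(B_r(x))}{\omega_Nr^N}\Bigr|\di\cH^N(x)\le C(N,v)\,r^2 .
\end{equation}
Kapovitch, Lytchak and Petrunin \cite{KLP} call this property finiteness of the mm-curvature, and proved it for Alexandrov surfaces. For $\RCD$ spaces the best previous result is due to Bru\`e, Mondino and Semola \cite{BMS}: the integral is at most $Cr$, and is $o(r)$.

On a manifold, \eqref{introvol} gives $\int_{B_1(o)}|\Ric|\le C(N,v)$ (Corollary~\ref{naber}). This is the noncollapsed form of Yau's problem, conjectured by Naber \cite[Conj.~2.18]{Naber}. It was known under a lower sectional curvature bound (Petrunin \cite{Pet}) and for K\"ahler manifolds (Jiang and Liu \cite{JL}). Bounds in $L^p$ with $p<1$ are due to Jiang--Naber and Cucinotta--Mondino, see the introduction of \cite{JL}. The statement is false without noncollapsing \cite{HZ,Xu}.

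Several of our tools have known models. Lemma~\ref{split}, Proposition~\ref{chart}(1) and Proposition~\ref{pack} are versions of the sharp cone splitting, transformation and packing theorems of Cheeger, Jiang and Naber \cite{CJN}. We prove them in the form needed here, with a covering argument modelled on \cite{NV}. Linear volume estimates through harmonic charts appear in \cite{BMS}, and Gauss--Bonnet on level sets of harmonic maps in \cite{Stern}. The final summation follows \cite{JN,JL}, and Proposition~\ref{offaxis} is the Riemannian counterpart of the key K\"ahler estimate of \cite{JL}. The main new points are the Hardy-type inequality of Lemma~\ref{hardy}, the conservation law of Proposition~\ref{GB}, the induction in Section~\ref{s5} that combines them, the proof of Proposition~\ref{offaxis}, and the reduction in Section~\ref{s7}.

\subsection*{Plan of the paper}

Section~\ref{s2} collects notation and preliminary estimates, and Section~\ref{s3} contains two summation lemmas. In Section~\ref{s4} we study harmonic charts on almost Euclidean balls, and in Section~\ref{s5} we prove \eqref{introvol} on such balls. Section~\ref{s6} treats the neighbourhood of the singular set and completes the proof of \eqref{introvol}. Section~\ref{s7} is devoted to \eqref{intro}.

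\section{Preliminary notions}\label{s2}

Unless otherwise stated, $N\ge3$, $k:=N-2$, and $(X,\dist,\m)$ is an $\RCD(-1,N)$ space with $\m=\cH^N$ and $\m(B_1(o))\ge v$. All balls are centered in $B_3(o)$ and have radius below a small $r_0(N,v)$, so that $\m(B_r)$ is comparable to $r^N$. Constants $c,C>0$ depend on $N$, $v$ and on parameters already fixed.

We write $r_B$ for the radius of $B$, $\lambda B$ for its concentric dilate, and $\D_r\subset\R^N$ for the Euclidean ball centered at $0$. Working \emph{at unit scale} on $B$ means rescaling so that $r_B$ becomes $1$. Repeated indices are summed. The boundary $\partial X$ is the closure of the set of points having a half-space as a tangent cone.

\subsection{Volume deficit and nets}

With $\mathrm{Vol}_{-1,N}$ the model volume, set
\[
\delta(x,r):=r^2+1-\frac{\m(B_r(x))}{\mathrm{Vol}_{-1,N}(r)},\qquad
\Pi(x,r):=\delta(x,2r)-\delta(x,r),\qquad \delta(B):=\sup_{x\in B}\delta(x,r_B).
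\]
By \cite{DPG}, $\delta$ is nondecreasing in $r$, $r^2\le\delta\le2$, and volumes of balls are continuous under Gromov--Hausdorff convergence. Moreover $B/2$ is almost Euclidean when $\delta(B)$ is small. Note that $\Pi(x,r)\ge r^2$.

For each dyadic $r$ fix a maximal $r/100$-separated set. The balls of radius $r$ centered on it are called \emph{net balls}. A member of a finite family of net balls is \emph{maximal} if it meets no strictly larger member. Following a chain of increasing radii, one sees that each member lies in $3B$ for a maximal $B$ of at least its radius. The maximal members split into $C$ disjoint families.

\subsection{Second order calculus}

We use freely the Poincar\'e and Sobolev inequalities, cut-off functions with bounded Laplacian \cite{MN}, interior gradient estimates \cite{Jiang}, and the stability of harmonic functions \cite{AH}. The tangent module has dimension $N$ and $\dv=\tr\nabla$ \cite{DPG,Han}. We write $\bD$ for the measure valued Laplacian. If $U\in H^{1,2}_0(B)$ and $\bD U=\mu$ in $B$, then
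\begin{equation}\label{pot}
|U|\le C\int_B\dist(\cdot,y)^{2-N}\di|\mu|(y),\qquad \int_B|\nabla U|\di\m\le Cr_B|\mu|(B).
\end{equation}
The first inequality is the Green function bound given by the Gaussian estimates \cite{JLZ}. The second follows from $\int_{\{|U|\le\lambda\}}|\nabla U|^2\le\lambda|\mu|(B)$ and the Sobolev inequality.

A vector field is \emph{regular} if it is bounded and lies locally in the Hodge space $H^{1,2}_H$ of \cite{Gigli}. Gradients of functions with constant Laplacian are locally regular, and multiplication by bounded Sobolev functions preserves regularity. By \cite[Sect.~3.6]{Gigli}, for $V$ regular and $\chi$ Lipschitz with compact support, the formula
\begin{equation}\label{ric}
\int\chi\di\mathbf{Ric}(V)=\int\chi\bigl((\dv V)^2-\tr(\nabla V)^2\bigr)+\langle(\dv V)V-\nabla_VV,\nabla\chi\rangle\di\m
\end{equation}
defines a measure $\mathbf{Ric}(V)\ge-|V|^2\m$. Hence
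\[
\bR(V):=\mathbf{Ric}(V)+2|V|^2\m,\qquad \bN(V):=\bR(V)+|\nabla V|^2\m
\]
are nonnegative quadratic forms in $V$. The form $\bR$ is tensorial with respect to Lipschitz functions, and by approximation $\bR(fV)\le\|f\|_\infty^2\bR(V)$ for bounded Sobolev $f$. Testing \eqref{ric} with $\chi^2$ gives, at unit scale,
\begin{equation}\label{cacc}
\bN(V)(B/2)\le C\int_B|V|^2+|\di V^\flat|^2+(\dv V)^2\di\m .
\end{equation}

For harmonic $f,w$ let $\nu_f:=\bN(\nabla f)\ge(|\Hess f|^2+|\nabla f|^2)\m$, with polarization $\nu_{f,w}$. Since $[\nabla f,\nabla w]$ is divergence free,
\begin{equation}\label{bil}
\int\chi\di\nu_{f,w}=\int-\Hess f(\nabla w,\nabla\chi)+2\chi\langle\nabla f,\nabla w\rangle\di\m .
\end{equation}
For a harmonic map $f=(f_1,\dots,f_j)$ let $G_f$ be the Gram matrix of the gradients, $\nu_f:=\sum\nu_{f_a}$ and $e_f(B):=r_B^{-k}\nu_f(B)$. Then $|\bD G_f|\le C\nu_f$. We call $f$ \emph{normalized} on $B$ if $\fint_BG_f=I$. In that case $r_B^2\le Ce_f(B)$ and $\fint_{B/2}|G_f-I|^2\le Ce_f(B)$. Define
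\[
\vartheta_j(B):=\min\bigl\{1,\ \inf\{e_f(B):f\colon B\to\R^j\text{ harmonic and normalized}\}\bigr\}.
\]
By the Poincar\'e inequality, $\vartheta_j(B')\le C\vartheta_j(B)$ if $B'\subset B$ have comparable radii.

\begin{lemma}\label{basic}
Let $f$ be normalized on $B$, with $e_f(B)$ small. At unit scale:
\begin{itemize}
\item[(1)] for $x\in B/4$ and $\rho\le1/8$,
\[
\Bigl|\fint_{B_\rho(x)}G_f-I\Bigr|\le C\sqrt{e_f(B)}+C\sum_{\rho\le2^{-j}\le1/8}e_f(B_{2^{-j}}(x));
\]
\item[(2)] if $f$ has $N$ components and $w$ is harmonic with $\fint_B|\nabla w|^2\le1$, there is $\xi\in\R^N$ with $\sup_{B/4}|\nabla(w-\xi\cdot f)|\le C\fint_B(|\Hess w|+|\Hess f|)$.
\end{itemize}
\end{lemma}
\begin{proof}
(1) On $B/2$ write $G_f=H+U$ with $H$ harmonic and $U\in H^{1,2}_0$. By \eqref{pot} and the mean value inequality, $|H-I|\le C\sqrt{e_f(B)}$ on $\frac38B$. Average the first bound in \eqref{pot} over $B_\rho(x)$.

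(2) Renormalize $f$ on $B/2$ and let $\xi=\fint_{B/2}\langle\nabla w,\nabla f\rangle$. Where $|G_f-I|\le\frac12$ the $\nabla f_i$ form a basis, and all gradients are bounded on $B/2$. So $|\nabla(w-\xi\cdot f)|\le C|\langle\nabla w,\nabla f\rangle-\xi|+C|G_f-I|$ on $B/2$. Apply the Poincar\'e inequality and the gradient estimate.
\end{proof}

\begin{lemma}\label{repl}
At unit scale, let $V_1,\dots,V_N$ be regular on $B$, with Gram matrix of mean at least $I/2$ on $B/4$, and let $w_i\in H^{1,2}(B)$. Then
\[
\vartheta_N(B/4)\le C\cE,\qquad\text{where }\ \cE:=\sum_i\Bigl(\bN(V_i)(B)+\int_B|V_i-\nabla w_i|^2\di\m\Bigr).
\]
\end{lemma}
\begin{proof}
We may assume that $\cE$ is small. Let $f_i$ be harmonic with $f_i-w_i\in H^{1,2}_0(B)$. As $|\dv V_i|\le C|\nabla V_i|$, testing with $f_i-w_i$ gives $\int_B|\nabla f_i-V_i|^2\le C\cE$. Applying \eqref{cacc} to $\nabla f_i-V_i$ we get $\nu_f(B/2)\le C\cE$. It remains to normalize $f$.
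\end{proof}

\subsection{Cone functions}

\begin{lemma}\label{cone}
Let $B=B_r(z)$ and $\Pi=\Pi(z,r)$. There is $h_z$ with $\Delta h_z=N$ on $B$ such that, at unit scale, $\|h_z-\dist_z^2/2\|_{W^{1,1}(B)}\le C\Pi$ and
\[
\int_{B/2}\bigl||\nabla h_z|^2-2h_z\bigr|+|\Hess h_z-g|^2\di\m+\bR(\nabla h_z)(B/2)\le C\Pi .
\]
\end{lemma}
\begin{proof}
Laplacian comparison \cite{Gigli1} gives $\bD\dist_z^2/2\le(N+C\dist_z^2)\m$. So for a.e.\ $\rho$ the total variation of $\bD\dist_z^2/2-N\m$ on $B_\rho(z)$ is at most $-\rho^{N+1}(\rho^{-N}\m(B_\rho(z)))'+C\rho^{N+2}$. Integrating over $[r,2r]$, the total variation on $B$ is at most $Cr^N\Pi$.

Let $h_z$ have the boundary values of $\dist_z^2/2$. Then \eqref{pot} gives the $W^{1,1}$ bound. The bound on $|\nabla h_z|^2-2h_z$ follows on $\frac34B$, where $\nabla h_z$ is bounded. Finally, test with a good cut-off the identity
\[
\tfrac12\bD(|\nabla h_z|^2-2h_z)=|\Hess h_z-g|^2\m+\mathbf{Ric}(\nabla h_z).\qedhere
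\]
\end{proof}

Call $S\subset B$ \emph{$(j,\theta)$-spread} if no map $S\to\R^{j-1}$ distorts distances by at most $\theta r_B$. A set that is not spread is covered by $C_1\theta^{1-j}$ balls of radius $3\theta r_B$.

\begin{lemma}\label{split}
Let $A\ge1$. If $S\subset B$ is $(j,\theta)$-spread, then $\vartheta_j(AB)\le C(\theta,A)\sup_S\Pi(\cdot,8Ar_B)$. If a measure $\mu$ on $B$ gives mass less than $\theta^{j-1}\mu(B)/(2C_1)$ to all balls of radius $3\theta r_B$, then
\begin{equation}\label{splitmu}
\vartheta_j(AB)\le C(\theta,A)\fint_B\Pi(\cdot,8Ar_B)\di\mu .
\end{equation}
In particular
\begin{equation}\label{T1}
\vartheta_N(B)\le C\fint_B\delta(\cdot,16r_B)\di\m .
\end{equation}
\end{lemma}
\begin{proof}
Work at unit scale. We may assume that the supremum $\Pi$ is small. For $y\in S$ take $h_y$ on $B_{8A}(y)$. Each $f=h_y-h_{y'}$ is harmonic with $e_f(2AB)\le C\Pi$, so $|\nabla f|^2$ is close in $L^1(AB)$ to a constant. Near $y$ one has $|\nabla(\dist_y^2-\dist_{y'}^2)|/2=\dist(y,y')+O(\dist_y)$, so this constant is close to $\dist(y,y')^2$.

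Thus $y\mapsto\nabla h_y$ maps $S$ with distortion at most $\theta/2$ into the Hilbert space with squared norm $\fint_{AB}|\cdot|^2$. The image cannot lie within $\theta/4$ of an affine $(j-1)$-plane. Choose inductively $y_0,\dots,y_j$ whose images are $\theta/4$ away from the affine span of the previous ones, and normalize $(h_{y_a}-h_{y_0})_a$.

For \eqref{splitmu} let $S$ be the set where $\Pi$ is at most twice its mean. For \eqref{T1} take $\mu=\m$.
\end{proof}

\begin{lemma}\label{model}
Let $B_n=B_{r_n}(z_n)$ be balls without boundary points, in spaces as above, and let $b_n\colon B_n\to\R^j$, $j\ge k$, be normalized with $\Pi(z_n,r_n)+e_{b_n}(B_n)\to0$. At unit scale, a subsequence of $B_n/4$ converges to a ball centered on the axis $\R^k$ of $\R^k\times C(S^1_\alpha)$, where the circle has length $\alpha\in(0,2\pi]$. If $j>k$ then $\alpha=2\pi$. If $j=k$ then $b_n-b_n(z_n)$ converges to the projection on $\R^k$, up to a rotation.
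\end{lemma}
\begin{proof}
The limit is $\RCD(0,N)$ and its volume ratio at the center $z$ is constant up to radius $1$. By \cite{DPG1}, $B_{1/2}(z)$ is a ball in a metric cone. The limit $b$ has zero Hessian and $G_b=I$. So $\langle\nabla b,\nabla\dist_z^2/2\rangle-b$ is constant, and $b-b(z)$ extends to the cone by homogeneity. By \cite[Lem.~1.21]{ABS} it splits off $\R^j$. The other factor is a noncollapsed cone of dimension at most two. It has no boundary, because absence of boundary passes to noncollapsed limits \cite[Th.~1.6]{BNS}.
\end{proof}

In this model $\delta(x,\rho)\le1-\alpha/2\pi$, with equality on the axis, and $\delta(x,\rho)=0$ off the axis for small $\rho$.

\section{Two summation lemmas}\label{s3}

A \emph{weight} is a function $0<\kappa\le1$ on balls such that
\begin{equation}\label{W}
\kappa(B)\le C\kappa(B')\le C^2(r_{B'}/r_B)^{3/2}\kappa(B)\qquad\text{if }r_B\le r_{B'}\text{ and }10B\cap10B'\ne\emptyset .
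\end{equation}
Put $[B]:=\kappa(B)r_B^k$. A family $\cA$ of net balls is \emph{$M$-packed} if $\sum[B_i]\le M[B]$ whenever the $B_i\in\cA$ are disjoint and contained in a ball $B$. In this section $\cA$ is finite, $M$-packed with $M\ge1$, and contained in a ball $B_0$, and $A\ge1$.

\begin{lemma}\label{carl}
One has
\[
\sum_{B\in\cA}[B]\Bigl(\vartheta_k(AB)+\inf_{3B}\Pi(\cdot,Ar_B)\Bigr)\le C(M,A)\,[B_0]\,\delta(CAB_0).
\]
\end{lemma}
\begin{proof}
We build a measure $\mu$, starting from $0$ and going through $\cA$ by increasing radius. If at its turn $\mu(3B)\le[B]$, we \emph{select} $B$ and add the mass $[B]$, distributed on $B$ proportionally to $\m$. In the end $\mu(3B)\ge[B]$ for all $B\in\cA$.

We claim that $\mu(B)\le CM[B]$ for every ball $B$. Consider the selected balls of radius at most $r_B$ that meet $B$. Going through them in reverse order, extract disjoint balls $B_i$ such that each of the others meets some $B_i$ selected later, and hence lies in $3B_i$. Their total mass is at most $2\sum[B_i]\le2M[3B]$. By \eqref{W}, the selected balls of a radius $r'>r_B$ contribute at most $C(r'/r_B)^{3/2}\kappa(B)r'^k(r_B/r')^N=C[B](r_B/r')^{1/2}$. The claim follows.

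For $B\in\cA$, balls of radius $9\theta r_B$ meeting $3B$ therefore have mass at most $CM\theta^k\mu(3B)$. So \eqref{splitmu} applies on $3B$ with $\theta=c/M$, and the term of $B$ is at most
\[
C(M,A)\int_{3B}\Pi(\cdot,24Ar_B)+\Pi(\cdot,Ar_B)\di\mu .
\]
At each radius the balls $3B$ have bounded overlap, and the sum over radii telescopes.
\end{proof}

\begin{lemma}\label{hardy}
Let $b$ be a harmonic map on $5AB_0$ with $|\nabla b|\le C$. Assume that
\[
\vartheta_{k+1}(AB)\ge c\kappa(B),\qquad e_b(AB)\le C\kappa(B)\qquad\forall B\in\cA .
\]
Then
\[
\sum_{B\in\cA}\kappa(B)\nu_b(B)\le C\sum_{B\in\cA}[B]\,\vartheta_k(4AB)+C(M)\,\nu_b(5AB_0).
\]
\end{lemma}
\begin{proof}
We may assume that $b$ is scalar. Fix $B\in\cA$ and work at unit scale on $B'=AB$. Put $\vartheta=\vartheta_k(4B')$ and $\beta=\fint_{4B'}|\Hess b|$. We claim that
\begin{equation}\label{hardyloc}
e_b(B')\le C\vartheta+C\beta^2/\kappa(B).
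\end{equation}
This is clear unless $\vartheta$ is a small multiple of $\kappa=\kappa(B)$. In that case take $f\colon 4B'\to\R^k$ normalized on $B'$ with $e_f(4B')\le C\vartheta$. Let
\[
w=b-\xi\cdot f,\qquad\xi=\fint_{B'}\langle\nabla b,\nabla f\rangle,\qquad\tau^2=\fint_{B'}|\nabla w|^2,\qquad E=\int\chi\di\nu_w,
\]
where $\chi$ is a cut-off between $B'$ and $2B'$. If $\tau>0$, the map $(f,w/\tau)$ is normalized on $B'$. So $c\kappa\le C\vartheta+E/\tau^2$, which gives $\tau^2\le CE/\kappa$. The gradient estimate and the Poincar\'e inequality give $\sup_{2B'}|\nabla w|\le C(\tau+\beta+\sqrt\vartheta)$.

Write $\nu_w=\nu_{b,w}-\nu_{\xi\cdot f,w}$. Estimate the first term by \eqref{bil}, where the zero order term is at most $Cr_B^2\le C\vartheta$, and the second by Cauchy--Schwarz:
\[
E\le C\beta\bigl(\sqrt{E/\kappa}+\beta+\sqrt\vartheta\bigr)+C\vartheta+C\sqrt{\vartheta E}.
\]
This proves \eqref{hardyloc}.

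It remains to bound $\sum_{\cA}\m(B)\bigl(\fint_{4AB}|\Hess b|\bigr)^2$. By packing and \eqref{W}, the members of $\cA$ of radius $\rho$ inside a ball $B^*$ have total volume at most $CM(\rho/r_{B^*})^{1/2}\m(B^*)$. Hence $\sum_{B\subset B^*}\m(B)\le CM\m(B^*)$. By Vitali's lemma, the balls for which the mean exceeds $\lambda$ have total volume at most $CM$ times the measure of the set where the maximal function of $1_{5AB_0}|\Hess b|$ exceeds $c\lambda$. The maximal theorem in $L^2$ concludes the proof.
\end{proof}

\section{Harmonic charts on almost Euclidean balls}\label{s4}

Let $B_*$ be a ball of radius $R$. An \emph{$\eps$-chart} is a harmonic map $u\colon B_*\to\R^N$, normalized on $B_*$, with $e_u(B_*)\le\eps^2$ and $\delta(B_*)\le\eps^2$. We fix one, with $\eps$ small. No constant in this section depends on $\eps$.

A ball $B=B_r(x)$ is \emph{inner} if $x\in\frac34B_*$ and $r\le R/1000$. Let $u^B=T_B(u-u(x))$ be normalized on $B$, with $T_B$ lower triangular with positive diagonal. Its existence is part of Proposition~\ref{chart}. Put
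\[
n(B):=e_{u^B}(B),\qquad
\kappa(B):=\max\Bigl\{\eps(r/R)^{3/2},\ \sup_{r\le\rho\le R/8}(r/\rho)^{3/2}\delta(B_\rho(x))\Bigr\}.
\]
This $\kappa$ is a weight. Since $R\le\eps$, it satisfies $r^2/\eps\le\kappa(B)\le\eps$. At unit scale on $B$ we write $u,G,\nu,\kappa$ for $u^B,G_{u^B},\nu_{u^B},\kappa(B)$. We also put $Z=G-I$, $J=\sqrt{\det G}$, and $Q=|Z|^2(1+|G^{-1}|)^{C}$ with $C=C(N)$ large.

\subsection{Regularity of the chart}

\begin{proposition}\label{chart}
Fix $p<\infty$ and let $\eps$ be small. For every inner ball $B$, at unit scale:
\begin{itemize}
\item[(1)] $n(B)\le C\min\{\eps^2,\kappa\}$.
\item[(2)] On $10B$ the map $u$ distorts distances by $o(1)$ as $\eps\to0$, and
\[
c\,\dist(x,x')^{1+C\eps}\le|u(x)-u(x')|\le C\dist(x,x'),\qquad\|G^{-1}\|_{L^p}\le C .
\]
Moreover $u(10B)\supset\D_8$ and $u_\sharp(J\m)=\di y$ on $\D_8$. Sobolev functions on $X$ are Sobolev in the coordinates $y=u$, with $\partial_i=(G^{-1})_{ij}\nabla u_j$.
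\item[(3)] $\fint_B|\Hess u|+\|Z\|_{L^p(10B)}\le C\sqrt{\eps\kappa}$.
\item[(4)] There is an affine matrix function $L(y)$, with coefficients $O(\sqrt{\eps\kappa})$, such that $\|Z-L\|_{L^3(\D_1)}\le C\kappa$.
\end{itemize}
\end{proposition}

By (2) and H\"older's inequality, multiplying by powers of $|G^{-1}|$ or passing between $\m$ and $\di y$ costs an arbitrarily small loss in integrability exponents. We use this without further comment.

\begin{proof}
(1) Fix a small $\theta$. Suppose that $n(B)$ and $\delta(16B)$ are small in terms of $\theta$. By \eqref{T1} there is $f\colon B\to\R^N$ normalized with $e_f(B)\le C\delta(16B)$. Put $\lambda^2=n(B)+e_f(B)$. Lemma~\ref{basic}(2) gives a matrix $\xi$ with $|\nabla(u-\xi f)|\le C\lambda$ on $B/4$.

As the small quantities tend to $0$, up to constants and subsequences, $f$ converges to an isometry and $(u-\xi f)/\lambda$ to a Euclidean harmonic map. The latter is within $C\theta^2$ of an affine map on $4\theta B$. By the gradient estimate, $|\nabla(u-\xi'f)|\le C\theta\lambda$ on $2\theta B$ for some bounded $\xi'$. Then \eqref{cacc} gives
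\[
n(\theta B)\le C\theta^2n(B)+C_\theta\,\delta(16B).
\]
Choose $\theta$ with $C\theta^2\le\theta^{3/2}/2$ and iterate from radius $R/100$.

(2) By (1), every $u^{B'}$ is almost isometric on $10B'$, and the normalizations on neighbouring balls of comparable size differ by $O(\eps)$. So, relative to $u=u^B$, we have $|T_{B'}|\le Cr_{B'}^{-C\eps}$ and $|T_{B'}^{-1}|\le C$ for $B'\subset10B$. This gives the H\"older bound.

The subset of $B'$ where $|G_{u^{B'}}-I|>\frac12$ has measure at most $Cn(B')\m(B')\le Cr_{B'}^{2-C\eps}\nu(B')$. Summing over the net balls of radius $\rho$ gives $\m\{|G^{-1}|>C\rho^{-C\eps}\}\le C\rho$. Hence $G^{-1}\in L^p$.

Differentiating $J$ and $G^{-1}$, we find
\[
\dv(J\partial_i)=-J(G^{-1})_{ij}\tr\Hess u_j=0 .
\]
So $u_\sharp(J\m)$ has zero gradient in $\D_8$, a ball that misses $u(\partial(10B))$. It is therefore a positive multiple of $\di y$. The factor is $1$ by the area formula \cite{Kir}, since $u$ is injective. The same identity gives integration by parts for $\partial_i$, and so the last assertion.

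(3) Let $\beta(B)=\fint_B|\Hess u|$. Split $G=H+U$ on $B/2$ as in Lemma~\ref{basic}. Then $\int|\nabla U|\le C\kappa$ by \eqref{pot}, and $|\nabla H|\le C(\beta(B)+\kappa)$ on $B/4$. Koszul's formula
\begin{equation}\label{koszul}
2\Hess u_i(\nabla u_j,\nabla u_l)=\langle\nabla u_j,\nabla G_{il}\rangle+\langle\nabla u_l,\nabla G_{ij}\rangle-\langle\nabla u_i,\nabla G_{jl}\rangle
\end{equation}
gives $|\Hess u|\le C|\nabla G|+C|Z||\Hess u|$. The last term has integral at most $C\kappa$. Hence $\beta(\theta B)\le C\theta\beta(B)+C_\theta\kappa$.

For $\rho\ge1$ we have $\kappa(\rho B)\le\min\{\eps,\rho^{3/2}\kappa(B)\}\le\rho^{3/4}\sqrt{\eps\kappa(B)}$. So iteration gives $\beta(B)\le C\sqrt{\eps\kappa}$. Applied to all sub-balls, this bounds the BMO seminorm of $G$. The John--Nirenberg inequality gives (3).

(4) For $\phi\in C_c^\infty(\D_8)$, harmonicity of $u$ means that
\begin{equation}\label{coord}
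\int\phi\di\bD G=\int Z\,J^{-1}G_{ij}\partial_{ij}\phi\di y,\qquad \int J^{-1}G_{ij}\partial_i\phi\di y=0 .
\end{equation}
So the Euclidean Laplacian of $Z$ equals $\bD G$ plus second derivatives of functions bounded by $CQ$. By (1) and the H\"older bound,
\begin{equation}\label{morrey}
\nu\bigl(u^{-1}(y+\D_\rho)\bigr)\le C\kappa\rho^{N-9/4}\qquad(y\in\D_2,\ \rho\le1).
\end{equation}
The part of the Newtonian potential of $\nu$ that comes from distances comparable to $\rho$ is thus at most $C\kappa\rho^{-1/4}$ in $L^\infty$ and $C\kappa\rho^2$ in $L^1$. So the potential is $O(\kappa)$ in $L^3$. By (3) and the Calder\'on--Zygmund inequality, $Z$ is harmonic in $\D_1$ up to an error $O(\kappa)$ in $L^3$.

Hence $\varrho(B):=\inf_L\|Z-L\|_{L^3(\D_1)}$ satisfies $\varrho(\theta B)\le C\theta^2\varrho(B)+C_\theta\kappa$. Iterate, starting from $\varrho\le C\eps$ at the top scale. The bound on $L$ follows from (3).
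\end{proof}

\subsection{Volume of balls and active balls}

\begin{proposition}\label{vol}
For an inner ball $B=B_r(x)$ and $0<\theta<1$,
\begin{equation}\label{harnack}
\delta(x,r/2)\le C_\theta\,n(2B)+C(\theta^{1/4}+\eps)\kappa(B).
\end{equation}
Moreover, for a fixed $c>0$,
\begin{equation}\label{T2}
\fint_{B_*/2}\delta(\cdot,cR)\di\m\le Ce_u(B_*).
\end{equation}
\end{proposition}
\begin{proof}
Work at unit scale, with $\rho=|y|$ and $\hat y=y/\rho$. Put $\mathsf q=\int_{\D_1}Q\rho^{1-N}\di y$. Along almost every ray,
\[
\partial_\rho\dist_x\le\sqrt{G^{-1}(\hat y,\hat y)}\le1-\tfrac12Z(\hat y,\hat y)+CQ .
\]
Also $J^{-1}=1-\frac12\tr Z+O(Q)$. Integrating along rays, with $a(\rho)=(\rho^{1-N}-\rho)/2N$, we get
\[
\int(1-\dist_x)_+\di\m\ge\int_{\D_1}(1-\rho)\bigl(1-\tfrac12\tr Z\bigr)+a\,Z(\hat y,\hat y)\di y-C\mathsf q .
\]
Let $\psi(\rho)=-\int_\rho^1a(s)\di s/s$, so that $\nabla(\psi y)=\psi I+a\,\hat y\otimes\hat y$. Use $\phi=\psi y_j$ in the second identity of \eqref{coord}, which is allowed by density, and sum over $j$:
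\[
\int aZ(\hat y,\hat y)\di y=\int\bigl(\tfrac{N-2}2\psi+\tfrac a2\bigr)\tr Z\di y+O(\mathsf q).
\]
The radial function $\Theta=\frac{N-2}2\psi+\frac a2-\frac{1-\rho}2$ has zero integral on $\D_1$. Indeed $\int(N\psi+a)=0$ and $\int a=\frac N2\int(1-\rho)$. So $\Theta=\Delta\Xi$, with $\Xi$ supported in $\overline\D_1$, $|\Xi|\le C\rho^{5/2-N}$ and $|\nabla^2\Xi|\le C\rho^{1-N}$. The first identity of \eqref{coord}, applied to mollifications of $\Xi$, bounds $|\int\Theta\tr Z|$.

Since $\int(1-\dist_x)_+\di\m=\int_0^1\m(B_\rho(x))\di\rho$ and $\delta$ is monotone, we conclude that
\[
\delta(x,r/2)\le Cr^2+C\int_{\D_1}\rho^{5/2-N}\di\nu+C\mathsf q .
\]
Here $r^2\le Cn(B)$, and $\mathsf q\le C\eps\kappa$ by Proposition~\ref{chart}(3). Splitting the integral at $\rho=\theta$ and using \eqref{morrey} gives \eqref{harnack}.

For \eqref{T2}, take $r=R/1000$ and integrate in $x$. The kernels are integrable by the H\"older bound on $u$, and $\int Q\le Ce_u(B_*)$ by the Sobolev inequality.
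\end{proof}

An inner net ball $B$ is \emph{active} if $n(B/2)\ge c_0\kappa(B)$, with $c_0$ fixed by the next lemma.

\begin{lemma}\label{parent}
Let $B=B_r(x)\subset B_*/2$ be inner. Either $\kappa(B)=\eps(r/R)^{3/2}$, or there is an active $B'\supset B$ of radius $r'\ge2r$ with $\kappa(B)\le C(r/r')^{3/2}\kappa(B')$.
\end{lemma}
\begin{proof}
If the first case fails, there are $\rho\ge r$ and $y\in B_\rho(x)$ with
\[
2\delta(y,\rho)\ge(\rho/r)^{3/2}\kappa(B)\ge\kappa(B_\rho(x)).
\]
This forces $\rho\le C\eps^{2/3}R$. By \eqref{harnack} with a small fixed $\theta$, $n(B_{4\rho}(y))\ge c\kappa(B_\rho(x))$. Take a net ball $B'$ of radius comparable to $\rho$ with $B'/2\supset B_{5\rho}(x)$.
\end{proof}

\begin{lemma}\label{gap}
(1) If $B$ is inner and $\vartheta_j(8B)\le\eta\kappa(B)$ with $\eta\le1$, then after a rotation the first $j$ components $b$ of $u^B$ satisfy $e_b(B)\le C(\eta+\eps)\kappa(B)$.

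(2) There is $A\ge1$ such that $\vartheta_{k+1}(AB)\ge c\kappa(B)$ for all active $B\subset B_*/2$.
\end{lemma}
\begin{proof}
(1) Let $f$ be almost optimal for $\vartheta_j(8B)$. By Lemma~\ref{basic}(2) and Proposition~\ref{chart}(3), $|\nabla(f-\xi u^B)|^2\le C(\eta+\eps)\kappa$ on $2B$, for a matrix $\xi$ with almost orthonormal rows. Apply \eqref{cacc}.

(2) Let $B'=B/\theta$ and $A=8/\theta$. The ball $AB$ is inner, since $n(B/2)\le C\eps^2$ forces $r_B\le C\eps^{2/3}R$. Suppose that $\vartheta_{k+1}(AB)\le\eta\kappa(B')$, and work at unit scale on $B'$. By (1) and Cauchy--Schwarz, all the measures $\nu_{ij}=\nu_{u_i,u_j}$ except $\nu_{NN}$ have mass $O(\sqrt{\eta+\eps}\,\kappa)$.

By \eqref{coord} and Proposition~\ref{chart}(3), the following hold as distributions, up to errors $O(\eps\kappa)$:
\[
2\nu_{ij}=\Delta Z_{ij},\qquad\partial_iZ_{ij}=\tfrac12\partial_j\tr Z,\qquad\text{and hence}\qquad\partial_i\nu_{ij}=\tfrac12\partial_j\nu_{ii}.
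\]
Thus every partial derivative of $\nu_{NN}$ is $O(\sqrt{\eta+\eps}\,\kappa)$ as a distribution. So $\nu(\theta B')\le(C\theta^N+C_\theta\sqrt{\eta+\eps})\kappa$. For small $\eta,\eps$ this gives $n(B)\le C\theta^2\kappa(B')\le C\theta^{1/2}\kappa(B)$. For small $\theta$ this is impossible, because $B$ is active.
\end{proof}

\subsection{A conservation law}

Let $b=(u_1,\dots,u_k)$, let $b^B$ consist of the first $k$ components of $u^B$, and put $\mathsf j_B=(\det\fint_BG_b)^{1/2}$. A function is \emph{adapted} to $B$ if it vanishes outside $B$ and, at unit scale, equals $\phi(u^B)$ with $\phi\in C_c^\infty(\D_{3/4})$, $0\le\phi\le1$ and $\|\phi\|_{C^2}\le C$.

\begin{proposition}\label{GB}
There are a linear functional $\sigma$, independent of $B$, and measures $\rho_B\ge0$ on the inner balls $B$, such that for $\chi$ adapted to $B$
\begin{equation}\label{sigma}
\sigma(\chi)=\mathsf j_B\Bigl(\int\chi\di\rho_B+O\bigl(\nu_{b^B}(B)+\sqrt{\kappa(B)}\,[B]\bigr)\Bigr).
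\end{equation}
Moreover $\rho_B(B)\le C[B]$ and $\vartheta_N(B/8)r_B^k\le C\rho_B(B/2)$. If $B$ is active, then $[B]\le C\rho_B(B/2)$.
\end{proposition}
\begin{proof}
\emph{Step 1: smooth metrics.} Consider a smooth metric in coordinates $y$, with inverse matrix $G$ near $I$. Let $E_1,\dots,E_N$ be the Gram--Schmidt frame of $\nabla y_1,\dots,\nabla y_N$, and let $\mathsf j=|\di y_1\wedge\dots\wedge\di y_k|$. Define
\[
W=\mathsf j\,(\nabla_{E_i}E_i-E_i\dv E_i)=-2\mathsf j\,E_i\dv E_i,\qquad W'=\nabla_{\nabla y_i}\nabla y_i-\Delta y_i\nabla y_i .
\]
Rotating $E_{N-1},E_N$ by an angle function $\theta$ changes $W$ by $\pm2*(\di\theta\wedge\di y_1\wedge\dots\wedge\di y_k)$, which is divergence free. At a given point we may therefore compute $\dv W$ assuming $\langle\nabla E_{N-1},E_N\rangle=0$. Then $|\nabla E_i|+|\nabla\mathsf j|\le C\sum_{a\le k}|\Hess y_a|$ at that point. The smooth form of \eqref{ric} gives
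\begin{equation}\label{smooth}
\begin{aligned}
\dv W&=\mathsf j\Scal+O\Bigl(\sum_{a\le k}|\Hess y_a|^2\Bigr),\\
\dv W'&=\sum_i\bigl(\Ric(\nabla y_i,\nabla y_i)+|\Hess y_i|^2-(\Delta y_i)^2\bigr).
\end{aligned}
\end{equation}
Let $\sigma_G(\chi)=-\int\di\chi(W)\di\mathrm{vol}$, and define $\sigma'_G$ likewise from $W'$. Both have the form $\int\mathsf c(G)[\partial G,\partial\chi]\di y$. Here $\mathsf c(G)$ is a bilinear form depending smoothly on the positive matrix $G$, with polynomial growth in $G$ and $G^{-1}$. By \eqref{smooth}, $\sigma_G-\sigma'_G$ has no term linear in $G-I$.

\emph{Step 2: definition of $\sigma$ and $\rho_B$.} These formulas make sense for the Gram matrix of our chart, and we set $\sigma=\sigma_{G_u}$. A lower triangular change of coordinates preserves the frame and multiplies $\mathsf j$ by a constant. So $\sigma=\mathsf j_B\sigma_{G_{u^B}}$, and we may work with $u^B$ at unit scale.

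Let $L$ be as in Proposition~\ref{chart}(4), and let $2\Gamma^i_{jl}=\partial_jL_{il}+\partial_lL_{ij}-\partial_iL_{jl}$. Integrating \eqref{koszul} by parts gives
\begin{equation}\label{mean}
\int\chi\Hess u_i(\nabla u_j,\nabla u_l)\di\m=\Gamma^i_{jl}\int\chi\di\m+O(\kappa).
\end{equation}
Taking for $\chi$ a fixed bump and using $\tr\Hess u_i=0$, we get
\begin{equation}\label{Gam}
\Gamma^i_{jj}=O(\kappa),\qquad\sum_{a\le k}|\Gamma^a|^2\le C\bigl(\nu_{b^B}(B)+\kappa^2\bigr).
\end{equation}

Put $w_i=u_i-\frac12\Gamma^i_{jl}u_ju_l$ and $\rho_B=\sum_i\bN(\nabla w_i)$. Since $\sum_i\bN(\nabla w_i-\nabla u_i)(B)\le C|\Gamma|^2\le C\eps\kappa$, the first and third bounds on $\rho_B$ hold. The second is Lemma~\ref{repl}. Next,
\[
\Hess w_i=\Hess u_i-\Gamma^i_{jl}\di u_j\otimes\di u_l+O(\sqrt\kappa\,|\Hess u|),
\]
and $\bR(\nabla w_i)-\bR(\nabla u_i)$ is bounded by $C\sqrt\kappa\,\nu$. Expanding the square and using \eqref{mean}, we obtain
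\begin{equation}\label{rhoB}
\int\chi\di\rho_B=\int\chi\di\nu-|\Gamma|^2\int\chi\di\m+O(\kappa^{3/2}).
\end{equation}

\emph{Step 3: Taylor expansion.} As $u$ is harmonic, $W'=\frac12\nabla\tr G$. So $\sigma'_G(\chi)=\int\chi\di\nu+O(r_B^2)$, and $r_B^2\le C\nu_{b^B}(B)$.

Let $\mathsf c$ be the coefficient of $\sigma_G-\sigma'_G$, and expand $\mathsf c(G)=\mathsf c(I)+\mathsf c'Z+O(Q)$. The constant term contributes nothing. The remainder contributes $O(\kappa^{3/2})$, because $\|\partial G\|_{L^{3/2}}\le C\sqrt\kappa$. In the middle term write
\[
\mathsf c'Z[\partial Z,\cdot]-\mathsf c'L[\partial L,\cdot]=\mathsf c'(Z-L)[\partial Z,\cdot]+\mathsf c'L[\partial(Z-L),\cdot].
\]
Both terms on the right contribute $O(\kappa^{3/2})$, the first by H\"older's inequality and the second after an integration by parts. So, up to $O(\kappa^{3/2})$, we may replace $G$ by the smooth matrix $I+L$ in $(\sigma_G-\sigma'_G)(\chi)$.

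For that metric the curvature is $O(\kappa)$, $\Hess y_i=\Gamma^i+O(\kappa)$, and $\Delta y_i=O(\kappa)$ by \eqref{Gam}. By \eqref{smooth} and \eqref{Gam},
\[
(\sigma_G-\sigma'_G)(\chi)=-|\Gamma|^2\int\chi\di\m+O\bigl(\nu_{b^B}(B)+\kappa^{3/2}\bigr).
\]
Together with \eqref{rhoB} this proves \eqref{sigma}.
\end{proof}

\section{The volume deficit on almost Euclidean balls}\label{s5}

The identity \eqref{sigma} bounds the mass of small balls as long as $b$ does not degenerate on them. We use Lemmas~\ref{carl} and \ref{hardy} to show that $b$ can be chosen so that it degenerates only on a small fraction of the mass.

\begin{theorem}\label{small}
There are $\eps_0,c>0$ such that, if $B_*$ has radius $R$ and $\delta(16B_*)\le\eps_0$, then
\[
\int_{B_*/4}\delta(x,s)\di\m(x)\le Cs^2R^k\,\vartheta_N(B_*)\qquad\forall s\le cR .
\]
\end{theorem}
\begin{proof}
By \eqref{T1} there is an $\eps$-chart $u$ with $e_u(B_*)\le2\vartheta_N(B_*)$ and $\eps=C\sqrt{\eps_0}$. For dyadic $s$, a \emph{test family of scale $s$} is one of the following:
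\begin{itemize}
\item[(I)] a disjoint family of active balls of radii at least $s$, with masses $\mu_B=[B]$;
\item[(II)] the family of net balls of radius $s$, with masses $\mu_B=\vartheta_N(B/8)s^k$.
\end{itemize}
In both cases the overlap is bounded and $\mu_B\le Cn(B)r_B^k$. Let $\mu(B)$ be the total mass of the members contained in $B$.

Call a ball \emph{admissible} if its radius is at most $c_*$ times the distance of its center from the complement of $B_*/2$. Here $c_*$ is so small that all the dilates used below are inner balls in $B_*/2$. Let $M(s)$ be the least constant such that $\mu(B)\le M(s)[B]$ for all admissible $B$ and all test families of scale at least $s$. It is finite, and it vanishes for large $s$. We find $M_0$ such that, for small $\eps$,
\begin{equation}\label{ind}
M(2s)\le M_0\quad\Longrightarrow\quad M:=M(s)\le M_0 .
\end{equation}
Below, $C$ is independent of $M_0$ and $\eps$, while $C'$ may depend on $M_0$.

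Fix a test family of scale $s$ and an admissible ball. Every ball in its $1000$-fold dilate is covered by boundedly many admissible balls of comparable size. So in that region $\mu(B)\le C(1+M)[B]$, and the active balls of radius at least $2s$ are $C'$-packed.

For a ball $B_0$ in that region, taken at unit scale, let $\cA$ be the family of active balls in $10B_0$ with radius in $[2s,1]$. Let $B=B_r(x)\subset7B_0$ with $s\le r\le1$. Its \emph{parent} $B'$ is the ball given by Lemma~\ref{parent} if that ball belongs to $\cA$, and is $B_0$ otherwise. In both cases \eqref{W} gives
\begin{equation}\label{par}
\kappa(B_\rho(x))\le C(\rho/r_{B'})^{3/2}\kappa(B')\qquad(r\le\rho\le r_{B'}).
\end{equation}
We normalize $u$ on $B_0$. Then $e_u(B)\le Cn(B)\le C\kappa(B)$ for the balls considered. Let $A$ be as in Lemma~\ref{gap}, and let $c_1$ be a small constant.

\medskip
\emph{Step 1: if, after a rotation, $b=(u_1,\dots,u_k)$ satisfies $e_b(100AB_0)\le C\sqrt\eps\,\kappa(B_0)$, then}
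\begin{equation}\label{step1}
\mu(B_0)\le\bigl(C+C'\sqrt\eps(1+M)\bigr)[B_0].
\end{equation}
By Lemmas~\ref{carl}, \ref{hardy} and \ref{gap}(2), $\sum_{\cA}\kappa(B)\nu_b(B)\le C'\sqrt\eps\,[B_0]$. Grouping balls by their parents and using \eqref{par}, we get the same bound for the sum over all net balls in $7B_0$ with radius in $[2s,1]$.

For $B\in\cA$ meeting $2B_0$, let $\ell(B)$ be the sum of $e_b(B')$ over the net balls $B'$ that meet $B$ and have radius in $[r_B,1]$. A \emph{hole} is a maximal ball among those with $\ell(B)\ge c_1$. By packing,
\begin{equation}\label{holes}
c_1\sum_{\text{holes }H}[H]\le C'\sum_{B'}e_b(B')[B']=C'\sum_{B'}\kappa(B')\nu_b(B')\le C'\sqrt\eps\,[B_0].
\end{equation}

Let $B=B_r(x)$, $s\le r\le1$, meet $2B_0$ and lie in no $3H$ with $r_H\ge r$. Its parent is $B_0$ or satisfies $\ell<c_1$. By \eqref{par}, the sum of $e_b(B_\rho(x))$ over dyadic $\rho\in[r,1]$ is at most $C(c_1+\eps)$. By Lemma~\ref{basic}(1), $|\fint_BG_b-I|\le\frac12$. Hence
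\begin{equation}\label{nondeg}
\mathsf j_B\ge c,\qquad\nu_{b^B}\le C\nu_b .
\end{equation}

Discard the members that meet some $6H$ with $r_H$ at least their radius. They lie in the balls $8H$, so by \eqref{holes} their mass is at most $C'\sqrt\eps(1+M)[B_0]$.

For each ball $B$ let $\psi_B$ be adapted to $B$ and equal to $1$ on $B/2$. List the holes and, in case (I), the remaining members contained in $B_0$, by decreasing radius. Let $\psi_1,\psi_2,\dots$ be the corresponding functions $\psi_{6H}$ and $\psi_B$. Let $\chi_B=\psi_B/\sum\psi_{B'}$ be the partition of unity given by the net balls of radius $s$. With $\chi=\psi_{2B_0}$, write
\[
\chi=\sum_i\chi\psi_i\prod_{j<i}(1-\psi_j)+\sum_{r_B=s}\chi\chi_B\prod_j(1-\psi_j).
\]
Each term is adapted to its ball. Indeed, in the chart of a ball of radius $r$, the derivatives of a cut-off at a larger radius $r'$ are $O(r/r')$, and boundedly many cut-offs of each radius are involved.

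We apply \eqref{sigma} to $\chi$ and to each term.
\begin{itemize}
\item One always has $\mathsf j_B\le C$ and $\nu_{b^B}(B)\le C[B]$. So $\sigma(\chi)\le C[B_0]$, and the term of a hole is at least $-C[H]$.
\item All other nonzero terms belong to balls that satisfy \eqref{nondeg} and have bounded overlap. Each is at least $-C\nu_b(B)-C\sqrt{\kappa(B)}[B]$.
\item For a remaining member in $B_0$ the function is at least $c$ on $B/2$, so this lower bound improves by $c\mu_B$.
\end{itemize}
For members of type (I) the error $\sqrt{\kappa(B)}[B]\le\sqrt\eps\,\mu_B$ is absorbed. For the balls of radius $s$, grouping by parents and using \eqref{par} and packing gives
\[
\sum_{r_B=s}\kappa(B)^{3/2}s^k\le C\sum_{B'\in\cA\cup\{B_0\}}\sqrt{\kappa(B')}\,[B']\,(s/r_{B'})^{1/4}\le C'\sqrt\eps\,[B_0].
\]
Adding up proves \eqref{step1}.

\medskip
\emph{Step 2: proof of \eqref{ind}.} Let $B_0$ be the admissible ball. Call $B\in\cA$ a \emph{neck} if $\vartheta_k(4000AB)\le\sqrt\eps\,\kappa(B)$. By Lemma~\ref{gap}(1), Step~1 applies to $5B$ for every neck $B$.

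For $B\in\cA$ let $\ell'(B)$ be the sum of $\kappa(B')$ over the $B'\in\cA$ that are not necks, meet $B$, and have $r_{B'}\ge r_B$. A ball of $\cA$ meeting $B_0$ is a \emph{stopping ball} if it is a neck or if $\ell'(B)\ge c_1$. By packing and Lemma~\ref{carl}, the maximal stopping balls $H$ that are not necks satisfy
\[
c_1\sum[H]\le C'\sum_{B'\text{ not a neck}}\kappa(B')[B']\le\frac{C'}{\sqrt\eps}\sum_{B'\in\cA}\vartheta_k(4000AB')[B']\le C'\sqrt\eps\,[B_0].
\]

Let $B=B_r(x)$ be a net ball, with $s\le r\le1$, that meets $B_0$ and meets no strictly larger stopping ball. The strictly larger balls of $\cA$ containing $B$ are not necks, and the smallest of them has $\ell'<c_1$. So their weights add up to less than $c_1$. Apply \eqref{par} to each $B_\rho(x)$ with $\rho\in[r,1]$ dyadic. We get $\sum_\rho\kappa(B_\rho(x))\le C(c_1+\eps)$. Lemma~\ref{basic}(1), applied to $u$, gives
\begin{equation}\label{nondegu}
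n(B)r_B^k\le C\nu_u(B).
\end{equation}

This holds for the maximal stopping balls, so the necks among them satisfy $\sum[B]\le C\nu_u(4B_0)\le C[B_0]$. A member of the test family either satisfies \eqref{nondegu}, or lies in $5B$ for a maximal stopping ball $B$. The members of the first kind have mass at most $C[B_0]$. Using \eqref{step1} for the necks, we obtain
\[
\mu(B_0)\le\bigl(C+C'\sqrt\eps(1+M)\bigr)[B_0].
\]
Thus $M\le C+C'\sqrt\eps(1+M)$. Take $M_0=2C+1$, and then $\eps$ with $C'\sqrt\eps\le\frac12$. This proves \eqref{ind}, and so $M(s)\le M_0$ for all $s$.

\medskip
\emph{Step 3: conclusion.} Cover $B_*/3$ by the halves of boundedly many admissible balls $B_0$ of radius comparable to $R$. Repeat Step~2 for the family (II), now declaring every ball of $\cA$ that meets $B_0$ a stopping ball. The maximal ones satisfy \eqref{nondegu}, so $\sum[B]\le C\nu_u(B_*)$, and each of them has $\mu(5B)\le C[B]$. The other members satisfy \eqref{nondegu}. Hence
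\[
\sum\vartheta_N(B/8)s^k\le C\nu_u(B_*),
\]
where the sum runs over the net balls of radius $s$ in $B_*/3$. Apply \eqref{T2} to an almost optimal chart on each $B/8$. Since the balls $B/16$ cover, we get $\int_{B_*/4}\delta(\cdot,cs)\di\m\le Cs^2\nu_u(B_*)$.
\end{proof}

\section{The volume deficit near the singular set}\label{s6}

In the first two subsections we assume that $\partial X\cap B_4(o)=\emptyset$.

\subsection{Packing of singular balls}

\begin{proposition}\label{pack}
For every $\eps>0$ there are $\lambda,M>0$ with the following property. If the balls $B_{r_i}(x_i)\subset B$ are disjoint and $\delta(x_i,\lambda r_i)\ge\eps$, then $\sum r_i^k\le Mr_B^k$.
\end{proposition}
\begin{proof}
We may assume that the family is finite. We call $r_i^k$ the mass of the index $i$.

\emph{Step 1: pinched centers.} We find $\zeta,M_1$ such that $\sum r_i^k\le M_1\rho^k$ whenever the balls are disjoint, their centers lie in a ball of radius $\rho\ge\max r_i$, and
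\begin{equation}\label{pinched}
\delta(x_i,r_i)\ge\eps,\qquad\delta(x_i,\rho/\zeta)-\delta(x_i,r_i)\le\zeta .
\end{equation}
We argue by induction on the integer part of $\log_2(\rho/\min r_i)$, at unit scale $\rho=1$. The constants $M_1,\eta,\theta,\zeta$ are chosen in this order.

Condition \eqref{pinched} survives if $\rho$ decreases or the $r_i$ increase. So the induction hypothesis and a covering by half-size balls give
\begin{equation}\label{apriori}
\sum\rho_i^k\le CM_1r^k
\end{equation}
for all disjoint balls $B_{\rho_i}(x_i)$ with $r_i\le\rho_i\le r$ and centers in a ball of radius $r\le10$. By Lemma~\ref{model} and \eqref{pinched},
\begin{equation}\label{gap2}
\vartheta_{k+1}(B_{8r}(x_i))\ge c\qquad(r_i\le r\le10).
\end{equation}
By Lemma~\ref{split}, the set of centers is therefore not $(k+1,\theta)$-spread. Mapping it to $\R^k$, we see that the indices with $r_i>\theta$ have mass at most $C$, with $C$ independent of $M_1$ and $\theta$.

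Let $\mu_r$ be the measure with mass $r_j^k$ at each $x_j$ such that $r_j\le\theta r$. Call an index with $r_i\le\theta$ \emph{good} if $\mu_r(B_r(x_i))\ge\eta r^k$ for all $r\in[r_i/\theta,1]$. For each of the other indices with $r_i\le\theta$, pick a radius $\rho_i$ at which this fails. Extract disjoint balls $B_{\rho_j/3}(x_j)$ such that each of these centers $x_i$ lies in some $B_{\rho_j}(x_j)$ with $\rho_j\ge\rho_i$. By \eqref{apriori}, these indices have mass at most $C\eta M_1$. We choose $\eta$ so that this is at most $1$.

Suppose that good indices exist. Let $\cA$ be the family of net balls $B$ of radius $r\le1$ such that $B/2$ contains a good $x_i$ with $r_i\le\theta r$. By \eqref{apriori}, $\cA$ is $CM_1$-packed for the weight $\kappa\equiv1$. Moreover \eqref{splitmu} applies to $\mu_r$ on $2B$, once $\theta$ is a small multiple of $\eta/M_1$. Summing over $\cA$ and using \eqref{pinched},
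\[
\sum_{B\in\cA}r_B^k\,\vartheta_k(40B)\le C'\zeta ,
\]
where $C'$ depends on $M_1,\eta,\theta$. In the same way \eqref{splitmu} gives a normalized $b\colon B_{1000}\to\R^k$ with $e_b\le C'\zeta$ on that ball, which is concentric with the unit ball. By \eqref{gap2} and Lemma~\ref{hardy} with $A=10$, we get $\sum_{\cA}\nu_b(B)\le C'\zeta$.

For good $i$ let $\ell_i$ be the sum of $e_b(B_{r/2}(x_i))$ over dyadic $r\in[r_i/\theta,1]$. By \eqref{apriori},
\[
\sum_ir_i^k\ell_i\le CM_1\sum_{\cA}\nu_b(B)\le C'\zeta .
\]
So $\ell_i\le\sqrt\zeta$ except for indices of mass at most $1$. For such $i$ and all $r\in[r_i,100]$, Lemma~\ref{basic}(1) shows that $e_b(B_r(x_i))$ and $|\fint_{B_r(x_i)}G_b-I|$ tend to $0$ with $\zeta$.

For two such indices, apply Lemma~\ref{model} on $B_{8d}(x_i)$ with $d=\dist(x_i,x_j)\ge r_i+r_j$. By \eqref{pinched}, any limit of $x_j$ has a volume deficit that is constant in the radius and at least $\eps$, so it lies on the axis. Hence $|b(x_i)-b(x_j)|\ge d/2$ for small $\zeta$. Comparing volumes in $\R^k$, these indices have mass at most $C$, with $C$ independent of $M_1$. The total mass is at most $2C+2=:M_1$, which closes the induction.

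\emph{Step 2: induction on the deficit.} Fix a lower bound for the radii. Let $P(E)<\infty$ be the supremum of $\rho^{-k}\sum r_i^k$ over disjoint families with centers in a ball of radius $\rho\ge\max r_i$ such that
\[
\delta(x_i,\lambda r_i)\ge\eps,\qquad\delta(x_i,\rho)\le E .
\]
Then $P(E)=0$ for $E<\eps$, and $\delta\le2$. So it suffices to prove $P(E)\le C(1+P(E-\zeta'))$, with $C,\zeta',\lambda$ independent of $E$ and of the lower bound.

At the cost of a constant, we may assume that the centers lie in a ball of radius $\rho_1=\zeta\rho/1000$ and that $r_i\le\rho_1$. For a small $\theta$, put
\[
S_i(r)=\{x_j\in B_r(x_i):r_j\le\theta r,\ \delta(x_j,\theta r)>E-\zeta'\}.
\]
Let $\rho_i\ge r_i/2$ be the largest $r=2^{-n}\rho_1$ for which $S_i(r)$ is not $(k,\theta)$-spread in $B_r(x_i)$.

The set $S_i(\rho_i)$ is covered by $C\theta^{1-k}$ balls of radius $3\theta\rho_i$. The other centers in $B_{\rho_i}(x_i)$ either have $r_j>\theta\rho_i$, or have $\delta(x_j,\theta\rho_i)\le E-\zeta'$. So the mass of the centers in $B_{\rho_i}(x_i)$ is at most
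\[
\bigl(C\theta P(E)+C_\theta(1+P(E-\zeta'))\bigr)\rho_i^k .
\]

If $\rho_i<\rho_1$, then $S_i(2\rho_i)$ is spread, and its points $y$ satisfy $\delta(y,\rho)-\delta(y,2\theta\rho_i)\le\zeta'$. So Lemmas~\ref{split} and \ref{model} apply on $B_{16\rho_i}(y)$. As $\zeta',\lambda\to0$ with $\theta$ fixed, both $y$ and $x_i$ converge to the axis. Hence $\delta(x_i,\rho_i/3)\ge E-\zeta$ for small $\zeta'$ and $\lambda$.

Extract disjoint balls $B_{\rho_i/3}(x_i)$ whose triples cover the centers. By Step~1, $\sum\rho_i^k\le C\rho_1^k$ with $C$ independent of $\theta$. Thus $P(E)\le C\theta P(E)+C_\theta(1+P(E-\zeta'))$, and we fix $\theta$ small.
\end{proof}

\subsection{A linear estimate off the axis}

\begin{proposition}\label{offaxis}
For all $\eps,\tau\in(0,1)$ there are $c,C>0$ such that, if $\delta(B_r(z))\ge\eps$, $y\in B_r(z)$ and $\delta(B_{\tau r}(y))\le\eps/2$, then
\[
\vartheta_N(B_{cr}(y))\le C\cE,\qquad\text{where }\ \cE:=\Pi(z,100r)+\vartheta_k(B_{100r}(z)).
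\]
\end{proposition}
\begin{proof}
We may assume that $\cE$ is small, and we take $r=1$. Let $h=h_z$ be given by Lemma~\ref{cone} on $B_{100}(z)$, and let $b$ be almost optimal for $\vartheta_k$. Indices $a,c$ run from $1$ to $k$. Put $X_a=\nabla b_a$ and
\[
H_{ac}=\langle X_a,X_c\rangle-\delta_{ac},\qquad H_a=\langle\nabla h,X_a\rangle-b_a,\qquad H_0=|\nabla h|^2-2h .
\]
Add constants to $b$ so that the $H_a$ have zero mean on $B_{25}(z)$. Let $\mathsf H$ denote the collection of all these functions, and let $\se=|\mathsf H|+|\Hess h-g|+|\Hess b|$. Then $|\nabla\mathsf H|\le C\se$. By the Poincar\'e inequality, and by Bochner's formula with Cauchy--Schwarz,
\begin{equation}\label{errors}
\int_{B_{25}(z)}\se^2\di\m+|\bD\mathsf H|(B_{25}(z))\le C\cE .
\end{equation}

Put $q=h-|b|^2/2$, $Y=\nabla q$, $H=H_{aa}$, and
\[
P_a=\langle X_a,Y\rangle=H_a-b_cH_{ac},\qquad S=|Y|^2-2q=H_0-2b_aH_a+b_ab_cH_{ac}.
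\]
Then $\Delta q=2-H$ and $\Hess q=g-X_a\otimes X_a+E$, where $E=O(\se)$ is trace free.

By Lemma~\ref{model}, $F=(b,q)$ is uniformly close to the projection on the axis together with half the squared distance from it. On the axis the deficit is almost $\eps$ or more, so $q(y)\ge\tau^2/10$. On $\Omega=\{\tau^2/100<q<2,\ |b|<2\}$, all balls of a small fixed radius satisfy the hypothesis of Theorem~\ref{small}.

\emph{Step 1: the angular field.} Let $\zeta$ be a Lipschitz function of $\mathsf H$, equal to $1$ for $|\mathsf H|\le c$ and to $0$ for $|\mathsf H|\ge2c$. Where $\zeta>0$ in $\Omega$, the $N-1$ gradients of $F$ are uniformly independent. In a chart $u$, let $\st$ be the field of length $\zeta$ along $*(\di F_1\wedge\dots\wedge\di F_{N-1})$, for the orientation given by $u$. Up to sign it does not depend on the chart.

By Proposition~\ref{chart}(2), the components of $\st$ lie in $W^{1,3/2}$. Put $\varrho=\sqrt{2q}$. Differentiating $\di F(\st)=0$ and $|\st|=\zeta$ gives
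\begin{equation}\label{dt}
\nabla\st=-\varrho^{-1}\st^\flat\otimes\nabla\varrho+O(\se),\qquad\Hess\varrho=\varrho^{-1}\st\otimes\st+O(\se).
\end{equation}
Here and below we use that $\se\ge c$ where $\zeta<1$. In particular $\nabla\st\in L^2$, and $\langle\st,\nabla f\rangle$ is locally in $H^{1,2}$ for harmonic $f$.

We check that $\st$ is regular. By Theorem~\ref{small} and \eqref{T1}, locally $\sum_{r_B=s}\vartheta_N(B)s^k\le C$ for all small dyadic $s$. Take almost optimal charts $f^B$ on these net balls, and a partition of unity $\chi_B$ supported in the balls $B/2$. The regular fields
\[
\st_s=\sum_B\chi_B\langle\st,\nabla f^B_i\rangle\nabla f^B_i
\]
converge to $\st$ in $L^2$. Since $\sum\nabla\chi_B=0$,
\[
\int|\nabla\st_s|^2\le C\int|\nabla\st|^2+C\sum_B\int_{B/2}|\Hess f^B|^2+s^{-2}|G_{f^B}-I|^2\le C .
\]
So the $\st_s$ are locally bounded in the Hilbert space $H^{1,2}_H$, and $\st$ belongs to it.

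Thus $\bR(\st)$ is a nonnegative measure on $\Omega$. By \eqref{dt} and $\langle\nabla\st,\st\rangle=\zeta\di\zeta$, both $(\dv\st)^2$ and $\tr(\nabla\st)^2$ are $O(\se^2)$. Let $w$ be a test function on $\{\tau^2/100<q<2,\ |b|<2\}\subset\R^{N-1}$. As $\di F(\st)=0$, formula \eqref{ric} gives
\begin{equation}\label{Rt}
\int w(F)\di\bR(\st)=\int\partial_qw\Hess q(\st,\st)+\partial_aw\Hess b_a(\st,\st)\di\m+O(\cE).
\end{equation}

\emph{Step 2: the integral in \eqref{Rt} is $O(\cE)$.} Push forward by $F$ to $\{|b|<2,\ |q|<2\}$. Let $m=F_\sharp\m$, and keep the name $f$ for $F_\sharp(f\m)$ when $f$ is one of the functions above. Write $\equiv$ for equality of distributions up to $O(\cE)$ on each test function, and use a subscript $q$ for $\partial_q$. Put
\[
\Lambda=\partial_a\partial_a,\qquad\mathcal L=\Lambda+2\partial_q\,q\,\partial_q,\qquad P=\partial_aP_a,\qquad K=\partial_a\partial_cH_{ac}.
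\]
The identities $\dv X_a=0$ and $\dv Y=2-H$ become
\begin{equation}\label{A}
\partial_am+\partial_cH_{ac}+\partial_qP_a=0,\qquad 2qm_q+P+S_q+H=0 .
\end{equation}
By \eqref{errors}, $\mathcal L\mathsf H\equiv0$. Hence
\begin{equation}\label{B}
\mathcal LH\equiv0,\qquad\mathcal LP\equiv-2K,\qquad\mathcal LS\equiv-4P-2H .
\end{equation}
For $f\in\{H_{ac},P_a,S\}$, integration by parts shows that $\langle X_a,\nabla f\rangle$ and $\langle Y,\nabla f\rangle$ push forward to $\partial_af$ and $2qf_q$, modulo $\equiv$.

The tensors $E$ and $\Hess b_a$ are trace free, and $X_a,Y/\varrho,\st$ is an orthonormal frame up to $O(|\mathsf H|)$. So, up to $O(\se^2)$,
\begin{align*}
\Hess q(\st,\st)&=1-E(X_a,X_a)-E(Y,Y)/2q\\
&=1-X_aP_a+\tfrac12YH-H-YS/4q,\\
\Hess b_a(\st,\st)&=-\Hess b_a(X_c,X_c)-\Hess b_a(Y,Y)/2q\\
&=-X_cH_{ac}+\tfrac12X_aH-\bigl(YP_a-P_a-\tfrac12X_aS\bigr)/2q ,
\end{align*}
where vector fields act as derivations. Therefore the distribution $\mathcal R$ defined on $\{q>0\}$ by the integral in \eqref{Rt} satisfies
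\[
\mathcal R\equiv-\partial_q\bigl(m-P+qH_q-H-\tfrac12S_q\bigr)-\partial_a\Bigl(-\partial_cH_{ac}+\tfrac12\partial_aH-\partial_qP_a+\frac{P_a}{2q}+\frac{\partial_aS}{4q}\Bigr).
\]
Eliminate $m_q$ by \eqref{A}, and use the first and third relations of \eqref{B}. This gives
\[
2q\mathcal R\equiv T:=-2P-\Lambda S+4qP_q+2qK+2qH_q .
\]

The distribution $T$ is defined across $q=0$. Eliminating $m$ from \eqref{A} gives $2qK_q+2qP_{qq}=\Lambda(P+S_q+H)$. Hence, by \eqref{B},
\[
T_q=\mathcal LP+2K+\mathcal LH\equiv0 .
\]
Moreover $T=0$ on $\{q<-1\}$, a region that $F$ does not reach. Every test function is the sum of a $q$-derivative of a test function and of a test function supported in $\{q<-1\}$. So $T\equiv0$. Choosing $w\ge0$ equal to $1$ near $F(y)$, we conclude that $\bR(\st)(B_c(y))\le C\cE$.

\emph{Step 3: conclusion.} By \eqref{dt}, the form $\beta=\st^\flat/\varrho$ satisfies $\di\beta=O(\se)$. In a chart around $y$, apply the Euclidean Poincar\'e lemma \cite{IL}: there is $\phi$ with
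\[
\|\di\phi-\beta\|_{L^{2N/(N-1)}}\le C\|\di\beta\|_{L^{2N/(N+1)}} .
\]
The first exponent is above $2$ and the second is below $2$. So $\int_{B_c(y)}|\di\phi-\beta|^2\di\m\le C\cE$, for a smaller $c$. Put
\[
w_1+iw_2=\varrho e^{i\phi},\qquad V_1+iV_2=e^{i\phi}(\nabla\varrho+i\st).
\]
By \eqref{dt}, $|\nabla V_j|+|V_j-\nabla w_j|\le C(\se+|\di\phi-\beta|)$. Also
\[
\bR(V_j)\le C\Bigl(\bR(\nabla h)+\sum_a\bR(X_a)+\bR(\st)\Bigr).
\]
Apply Lemma~\ref{repl} to $X_1,\dots,X_k,V_1,V_2$.
\end{proof}

\subsection{The volume estimate}

\begin{theorem}\label{volume}
Let $N\ge2$ and let $(X,\dist,\cH^N)$ be an $\RCD(-1,N)$ space with $\cH^N(B_1(o))\ge v$. Then for $0<s\le1$
\[
\int_{B_1(o)}\Bigl|1-\frac{\cH^N(B_s(x))}{\omega_Ns^N}\Bigr|\di\cH^N(x)\le C(N,v)\begin{cases}s&\text{in general,}\\ s^2&\text{if }\partial X\cap B_4(o)=\emptyset .\end{cases}
\]
\end{theorem}
\begin{proof}
It suffices to estimate $\int\delta(\cdot,s)\di\m$ for small $s$. The case $N=2$ follows from $N=3$ applied to $X\times\R$, since by Fubini's theorem $\delta_X(x,s/2)\le C\delta_{X\times\R}((x,0),s)$.

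Assume first that $\partial X\cap B_4(o)=\emptyset$. Let $\eps=\eps_0$ be as in Theorem~\ref{small}, let $\lambda\le1$ be given by Proposition~\ref{pack} for $\eps/2$, and fix a small $r_1$. The function
\[
\rho(y)=\min\bigl\{r_1,\ \inf\{r\ge s:\delta(x,\lambda r)\ge\eps\text{ for some }x\in B_r(y)\}\bigr\}
\]
is $1$-Lipschitz. Choose disjoint balls $W_i=B_{\rho_i/100}(y_i)$, with $\rho_i=\rho(y_i)$, such that the $5W_i$ cover $B_1(o)$. The balls $B_{\rho_i/2}(y_i)$ split into boundedly many disjoint families.

For any fixed $C_2$, Proposition~\ref{pack} shows that there are at most $Cs^{-k}$ indices with $\rho_i\le C_2s$. They contribute at most $Cs^2$. For the other indices, if $C_2$ is large, Theorem~\ref{small} applies on the balls $B_{c\rho_i}(y)$ with $y\in5W_i$, and gives
\[
\int_{5W_i}\delta(\cdot,s)\di\m\le Cs^2\rho_i^k\Theta_i,\qquad\Theta_i:=\sup_{y\in5W_i}\vartheta_N(B_{c\rho_i}(y))\le1 .
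\]
We show that $\sum\rho_i^k\Theta_i\le C$. There are boundedly many indices with $\rho_i=r_1$. By Proposition~\ref{pack}, $\sum\rho_i^k\le C$ over the indices for which $\delta(x,\lambda\rho_i/4)\ge\eps/2$ at some $x\in B_{\rho_i/4}(y_i)$.

To each remaining index associate a net ball $B$ of radius $r\in[8\rho_i,16\rho_i)$, centered within $r/100$ of $y_i$. Then $B/2$ contains a point with $\delta(x,\lambda r/2)\ge\eps$. By Proposition~\ref{pack}, these balls form a $C$-packed family for the weight $\kappa\equiv1$, and each of them is used boundedly many times. Proposition~\ref{offaxis}, applied with any $z\in3B$ and radius $4r$, gives
\[
\Theta_i\le C\Bigl(\vartheta_k(500B)+\inf_{3B}\Pi(\cdot,400r)\Bigr).
\]
Lemma~\ref{carl} bounds the sum. This proves the estimate of order $s^2$.

In general, $\m(B_\rho(\partial X)\cap B_2(o))\le C\rho$ by \cite[Th.~1.4]{BNS}. So the points within $10s$ of $\partial X$ contribute at most $Cs$. For dyadic $\rho\ge5s$, the points at distance between $\rho$ and $2\rho$ from $\partial X$ are covered by $C\rho^{1-N}$ balls of radius $\rho/5$. By the first part, rescaled, each of these contributes at most $Cs^2\rho^{N-2}$. The sum over $\rho$ is at most $Cs$.
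\end{proof}

\begin{corollary}\label{naber}
If $(M^N,g)$ is a complete Riemannian manifold with $\Ric\ge-g$ and $\mathrm{vol}(B_1(o))\ge v$, then $\int_{B_1(o)}|\Ric|\di\mathrm{vol}\le C(N,v)$.
\end{corollary}
\begin{proof}
The integrand in Theorem~\ref{volume} is $|\Scal|s^2/(6(N+2))+O(s^4)$. Let $s\downarrow0$, and use $|\Ric|\le\Scal+2N$.
\end{proof}

\section{Sharp $L^p$-convergence for noncollapsed spaces}\label{s7}

Let $\phi_i$ and $\lambda_i$ be the eigenfunctions and eigenvalues of $-\Delta$. By \cite[Sect.~4]{AHPT}, $g_t=\sum_ie^{-2\lambda_it}\di\phi_i\otimes\di\phi_i$. Let $\bar g_t^\ell$ be obtained from $\bar g_t$ by keeping only the terms with $i\le\ell$. Norms of tensors are Hilbert--Schmidt norms.

\begin{theorem}\label{main}
Let $N\ge2$ and let $(X,\dist,\cH^N)$ be a compact $\RCD(K,N)$ space with $\cH^N(X)\ge v$ and $\mathrm{diam}\,X\le D$. Put $\gamma=1$ if $\partial X=\emptyset$, and $\gamma=1/2$ otherwise. There is $C=C(K,N,v,D)$ such that
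\[
\|\bar g_t-g\|_{L^p}\le Ct^{\gamma/p}\qquad\forall\,0<t\le1,\ 1\le p<\infty .
\]
The same bound holds for $\bar g_t^\ell$ if $\ell\ge C(t^{-1}\log(2/t))^{N/2}$.
\end{theorem}
\begin{proof}
We compare $p_t$ with $q_t(x,y)=(4\pi t)^{-N/2}e^{-\dist(x,y)^2/4t}$. By Theorem~\ref{volume}, rescaling and a covering,
\[
\int_X\Bigl|1-\frac{\m(B_r(x))}{\omega_Nr^N}\Bigr|\di\m(x)\le Cr^{2\gamma}\qquad\forall r>0 .
\]
By Cavalieri's formula, for $j=0,1$ the function $\int(\dist^2/t)^jq_t\di\m$ therefore differs from its Euclidean value by $O(t^\gamma)$ in $L^1$.

\emph{Step 1: comparison of the kernels.} For fixed $y$, consider the measure
\[
\mu_t^y:=(\partial_t-\bD)q_t(\cdot,y)=\frac{q_t}{4t}\bigl(\bD\dist_y^2-2N\m\bigr).
\]
By Laplacian comparison its positive part has bounded mass. Its total mass is $t^{-1}\int(\dist^2/4t-N/2)q_t\di\m$, whose Euclidean value is $0$. Hence $\int|\mu_t^y|(X)\di\m(y)\le Ct^{\gamma-1}$.

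For a.e.\ $y$, the measures $q_s(\cdot,y)\m$ converge to the Dirac mass at $y$ as $s\downarrow0$. So Duhamel's formula gives
\[
q_t(x,y)-p_t(x,y)=\int_0^t\!\!\int_Xp_{t-s}(x,z)\di\mu_s^y(z)\di s .
\]
For $s\le t$ we have $(1+\dist_y^2/t)|\mu_s^y|\le C|\mu^y_{2s}|$. The Gaussian bounds for $p$ and $\nabla p$ \cite{JLZ} then give
\begin{equation}\label{pq}
\iint\Bigl(1+\frac{\dist^2}t\Bigr)\bigl(|p_t-q_t|+\sqrt t\,|\nabla_x(p_t-q_t)|\bigr)\di\m\di\m\le C\int_0^t\sqrt{\frac t{t-s}}\;s^{\gamma-1}\di s\le Ct^\gamma .
\end{equation}

\emph{Step 2: the Gaussian metric.} Let $\tilde g_t$ be defined like $\bar g_t$, with $q_t$ in place of $p_t$. Since $|\nabla p_t|+|\nabla q_t|\le Ct^{-(N+1)/2}$, \eqref{pq} gives $\|\bar g_t-\tilde g_t\|_{L^1}\le Ct^\gamma$.

Put $\tau=t/2$ and $\xi=\di_x\log q_\tau$. Since $q_t^2=(8\pi t)^{-N/2}q_\tau$, we have
\[
\tilde g_t=2\tau\int q_\tau\,\xi\otimes\xi\di\m(y),\qquad\tr\tilde g_t=\int\frac{\dist^2}{2\tau}\,q_\tau\di\m(y).
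\]
In particular $\|\tr\tilde g_t-N\|_{L^1}\le Ct^\gamma$.

Let $P_\tau$ be the heat semigroup. The reverse Poincar\'e inequality \cite[Th.~6.5]{AGS} gives $2\tau|\nabla P_\tau f|^2\le(1+C\tau)P_\tau(f^2)$. Applying it to a countable dense set of continuous functions $f$, we get by duality
\[
2\tau\int\frac{\di_xp_\tau\otimes\di_xp_\tau}{p_\tau}\di\m(y)\le(1+C\tau)g\qquad\m\text{-a.e.}
\]
For a vector $V$, omitting the subscript $\tau$,
\[
\frac{\di p(V)^2}{p}\ge2\xi(V)\di p(V)-\xi(V)^2p=q\,\xi(V)^2+2\xi(V)\di(p-q)(V)-\xi(V)^2(p-q).
\]
As $|\xi|=\dist/2\tau$, \eqref{pq} gives $\tilde g_t-g\le Fg$ for a function $F\ge0$ with $\|F\|_{L^1}\le Ct^\gamma$. Therefore $|\tilde g_t-g|\le C(F+|\tr\tilde g_t-N|)$.

\emph{Step 3: conclusion.} We have proved the case $p=1$. The Gaussian bounds give $|\bar g_t|\le C$, and interpolation gives all $p$.

Finally, $0\le g_t-g_t^\ell\le e^{-\lambda_{\ell+1}t}g_{t/2}$, so $|\bar g_t-\bar g_t^\ell|\le Ce^{-\lambda_{\ell+1}t}$. The bound $\sum_ie^{-\lambda_is}\le C\max\{1,s^{-N/2}\}$ implies $\lambda_\ell\ge c\ell^{2/N}$ for $\ell\ge C$. So $|\bar g_t-\bar g_t^\ell|\le Ct$ for $\ell$ as in the statement.
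\end{proof}

\begin{remark}
By Theorem~\ref{volume}, the same rates hold for the other normalization in \cite{AHPT}, in which $\omega_Nt^{N/2}$ is replaced by $\m(B_{\sqrt t}(x))$.
\end{remark}

\begin{remark}[Optimality]
Consider $[0,\pi]\times\mathbb T^{N-1}$, which has boundary, and $(\mathbb T^2/\{\pm1\})\times\mathbb T^{N-2}$, which has none. Both are noncollapsed $\RCD(0,N)$ spaces, and both are quotients of a flat torus by an involution $\iota$. Their heat kernel is $p^{\mathbb T}_t(x,y)+p^{\mathbb T}_t(\iota x,y)$, and its $x$-derivatives normal to the fixed set of $\iota$ vanish on that set.

Hence, for a unit normal vector $V$ and small $t$, one has $\bar g_t(V,V)\le Cd^2/t$ at distance $d$ from the fixed set. So $|\bar g_t-g|\ge1/2$ within distance $c\sqrt t$ of it. This neighbourhood has volume comparable to $t^{1/2}$ in the first example and to $t$ in the second. Thus $\|\bar g_t-g\|_{L^p}\ge ct^{\gamma/p}$ for every $p$, and neither exponent in Theorem~\ref{main} can be improved.
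\end{remark}

\end{document}
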